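# Near-Linear-Time Decremental Distance Oracles against an Adaptive Adversary via Dynamic Low-Diameter Decompositions

Claude

*Autonomous unpublished manuscript*

## Abstract

A decremental distance oracle reports approximate distances between any two nodes of a graph that loses edges over time. On sparse graphs, all published oracles need superpolylogarithmic time per deletion. We give a randomized oracle for weighted undirected graphs with stretch $O(\log^3 n)$, query time $O(\log\log n)$, and total update time $m\operatorname{polylog} n$. It works against an adaptive adversary. This answers, for randomized algorithms, the decremental case of a question of Forster, Nazari, and Probst Gutenberg [STOC 2023].

Like Forster and Goranci [STOC 2019], we maintain a hierarchy of low-diameter decompositions driven by exponential random variables, and we bound the changes passed between its layers separately from the time spent finding them. The main difficulty is that the adversary can locate random cluster centers and isolate them. We therefore monitor each cluster with hidden samples of all densities, arranged so that every sample has more entropy than the algorithm ever reveals about it.

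As a second application, we maintain $(1+\epsilon)$-approximate single-source distances against an adaptive adversary in total time $m\epsilon^{-3}\operatorname{polylog} n$.

## 1 Introduction

Trading accuracy for speed is a basic principle in computing distances. In a static graph with $n$ nodes and $m$ edges, preprocessing in time $\tilde O(m)$ suffices to answer every distance query up to a logarithmic factor, called the *stretch* [TZ05]. (The notation $\tilde O$ hides factors polylogarithmic in $n$.) Can a similar guarantee be kept, in the same total time, while the edges are deleted one by one? The question is most demanding when each deletion may depend on the earlier answers, that is, when the adversary is *adaptive*.

Forster, Nazari, and Probst Gutenberg [FNP23] pointed out an $n^{o(1)}$ bottleneck in the update time of all earlier partially dynamic distance algorithms on sparse graphs. They posed the problem of achieving polylogarithmic stretch together with polylogarithmic update time, asking for deterministic algorithms and emphasizing adaptive adversaries. They solved it for insertions. In this paper we solve it for deletions, with a randomized algorithm that withstands an adaptive adversary.

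A related construction is the dynamic low-diameter decomposition (LDD) of Forster and Goranci [FG19]. They maintain the exponential random-shift clustering of Miller, Peng, and Xu [MPX13] through a bounded-depth distance computation from an artificial source. They then stack such decompositions, which is affordable because a decomposition changes far less often than its update time suggests. Their analysis uses one source of randomness to control which edges are cut, and another to control how often nodes change clusters.

Our design has similar features, but theirs faces two obstacles in our setting. First, their total update time grows linearly with the cluster diameter. Second, an adaptive adversary can discover the centers and remove them cheaply.

**Related Work.** Decremental distance computation goes back to Even and Shiloach [ES81]. For a single source and stretch $1+\epsilon$, total update time $m^{1+o(1)}$ was achieved against an oblivious adversary by Henzinger, Krinninger, and Nanongkai [HKN18], and deterministically by Bernstein, Probst Gutenberg, and Saranurak [BGS21]. Cui, Li, Miao, and Wang [CLMW26] recently reached this bound in directed graphs.

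For all pairs and an oblivious adversary, Chechik [Che18] obtained logarithmic stretch in total time $m^{1+o(1)}$; see also Łącki and Nazari [ŁN22]. Against an adaptive adversary, Chuzhoy [Chu21] obtained polylogarithmic stretch in total time $O(m^{1+\delta})$ for every constant $\delta>0$. Deterministic fully dynamic oracles achieve stretch and update time $n^{o(1)}$ [KMP24], or stretch $2^{\operatorname{poly}(1/\delta)}$ with update time $n^\delta$ [HLS24]. Constant stretch with subpolynomial update and query time would refute the 3SUM and APSP hypotheses [ABKZ22].

We borrow several ideas.

- Growing balls with exponentially distributed radii is standard [Bar96]. Doing so under deletions, guided by one random center per cluster, follows Chechik and Zhang [CZ20] and Forster, Goranci, and Henzinger [FGH21].
- Samples of geometrically decreasing density appear in [TZ05]. Union bounds over short transcripts are used in adaptive data analysis [DFH+15] and robust streaming [BJWY20].
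- In the static setting, crude distance information has been boosted by optimizing node potentials [She17, BFKL21, Li20, ASZ20]. Our descent directions, and the construction of each scale from smaller ones, follow the oblivious routing of Rozhoň et al. [RGH+22].
- Dual solutions are used to handle deletions in [BCK+24]. Our exponential test function is modeled on Agmon's decay estimates [Agm82].

**Our Results.** Throughout, graphs are undirected and have positive integer edge lengths bounded by a polynomial in $n$. Our main result is the following.

**Theorem 1.1.** *There is a decremental distance oracle with stretch $O(\log^3 n)$, query time $O(\log\log n)$, and total update time $\tilde O(m)$. The guarantees hold with high probability against an adaptive adversary.*

The oracle is read off a hierarchy of decompositions, one for each distance scale. Definition 2.1 gives the precise notion. At scale $i$, clusters have diameter $O(2^i\log^3 n)$, and every ball of radius less than $2^i$ lies inside some cluster.

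**Theorem 1.2.** *An LDD hierarchy can be maintained under edge deletions in total time $\tilde O(m)$. Clusters are only ever split, and each node undergoes $O(\log^2 n)$ changes per scale. The guarantees hold with high probability against an adaptive adversary that sees all changes to the hierarchy.*

The same hierarchy also gives nearly exact distances from a fixed source.

**Theorem 1.3.** *For every $0<\epsilon\le1$, there is a decremental algorithm that maintains $(1+\epsilon)$-approximate distances from a given source, with constant query time and total update time $\tilde O(m/\epsilon^3)$. The guarantees hold with high probability against an adaptive adversary.*

Our algorithms report distances but not paths, and we have not optimized the logarithmic factors. The deterministic form of the question in [FNP23] remains open.

**Structure of this Paper.** Section 2 fixes notation, and Section 3 outlines the ideas. We then present the oracle (Section 4), the hierarchy (Section 5), and the single-source data structure on which the hierarchy relies (Section 6).

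## 2 Preliminaries

**Graphs.** The input is a simple graph $G=(V,E)$, initially without isolated nodes. Its edges have lengths $\ell_e\in\{1,\dots,W\}$, where $W\le n^{O(1)}$. For $C\subseteq V$, let $\operatorname{vol}(C)$ be the sum of the initial degrees of its nodes. A function $g$ on the nodes of a graph is *$L$-Lipschitz* if $|g(u)-g(v)|\le L\ell_{uv}$ for every edge $uv$. Then $|g(u)-g(v)|\le L\operatorname{dist}(u,v)$ for all $u,v$.

Set $I=\lceil\log_2(nW)\rceil$. Let $K=\Theta(\log n)$ be an odd integer with a sufficiently large hidden constant. In particular, $K\ge I+2$ and $K\ge1+\log_{10/9}n$. Set $\alpha=72K^3$.

**Definition 2.1.** A *decomposition at scale $i$* consists of $K$ partitions $\mathcal P_1,\dots,\mathcal P_K$ of $V$ into *clusters*, together with *margins* $\pi_1,\dots,\pi_K:V\to\{0,\dots,2^i\}$, such that:

- **(P1)** Any two nodes in the same cluster are at distance at most $\alpha2^i$ in $G$.
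- **(P2)** For every cluster $X\in\mathcal P_k$, the function $\pi_k\cdot\mathbf 1_X$ is 1-Lipschitz on $G$.
- **(P3)** Every node $v$ has $\pi_k(v)=2^i$ for some $k$.

An *LDD hierarchy* consists of one decomposition for each scale $i=1,\dots,I$. A node undergoes a *change* when it moves to a newly created cluster or one of its margins decreases.

Property (P2) can be restated edge by edge. On an edge $e$ inside a cluster, the two margins differ by at most $\ell_e$. On an edge $e$ between clusters, both margins are at most $\ell_e$. In particular, $\pi_k$ itself is 1-Lipschitz.

**Exponential Distribution.** Let $\delta$ be an exponential random variable of rate $\beta$, rounded down. For integers $a$ and $b\ge0$, we have $\Pr[\delta\ge b]=e^{-\beta b}$, and memorylessness gives
$$\Pr[\delta<a+b\mid\delta\ge a]\le\beta b. \tag{1}$$
We assume that such variables, and uniformly random nodes, can be sampled in polylogarithmic time.

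**Dynamic Algorithms.** The *total update time* includes preprocessing and all deletions. An *adaptive adversary* chooses each operation as a function of all previous outputs. As usual, it does not see the algorithm's memory or measure its running time. "With high probability" means with probability at least $1-n^{-c}$ over the entire run, for any desired constant $c$.

## 3 Technical Overview

**Low-Diameter Decomposition.** Consider one partition. Whenever a node $v$ is far from the bulk of its cluster, we cut out a ball around $v$ with an exponentially distributed radius. The radius is fresh, so the adversary cannot aim at the boundary. If each new cluster is smaller than its parent by a constant factor, then each node moves only $O(\log n)$ times.

The task is to notice such nodes $v$. Against an oblivious adversary, it suffices to maintain distances from one random center. An adaptive adversary, however, can locate this center by pushing a few nodes away and watching when they are cut out. It can then isolate the center and force a rebuild.

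For a cluster of $N$ nodes we instead use $O(\log N)$ levels. Level $j$ has $K$ samples of about $N/2^j$ nodes each, and its reach is proportional to $j$. This mirrors random-shift clustering, where an exponentially small fraction of the nodes reaches $j$ units far. A node raises an alarm at level $j$ if most samples of that level are out of reach, and we always serve the lowest alarm first.

A cut at level $j$ therefore removes more than $K/2$ sampled nodes of level $j-1$. This can happen only $O(N/2^j)$ times. Everything revealed about level $j$ thus fits into $O((N/2^j)\log n)$ bits. That is too little to steer a large ball around most of its $K$ samples.

**Distance Estimates.** We need distances to the samples in a total time that does not depend on the depth $D$. We maintain node potentials that nearly minimize a convex energy, using descent directions supplied by the smaller scales. Neither deletions nor changes to the directions increase the energy. Each descent step decreases it in proportion to the cost of the step. When no step is possible, an exponential test function shows that *every* potential is accurate.

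Each scale thus has the same quality $\alpha$ and the same bound on its number of changes, however many scales lie below it. Nothing compounds along the hierarchy.

One mismatch remains. The short paths promised by (P1) at a smaller scale may leave the cluster in which we are working. We represent them by auxiliary *hub* nodes, and we use the resulting graph both for estimating distances and for growing balls.

## 4 Dynamic Distance Oracle

**Theorem 4.1 (Restatement of Theorem 1.1).** *There is a decremental distance oracle with stretch $O(\log^3 n)$, query time $O(\log\log n)$, and total update time $\tilde O(m)$, with high probability against an adaptive adversary.*

*Proof.* We maintain the hierarchy of Theorem 1.2. For every node $u$ and scale $i$, we also store an index $k$ with $\pi_k(u)=2^i$.

Given a query $u\ne v$, say that scale $i$ *accepts* if $v$ lies in the cluster $X\in\mathcal P_k$ of $u$. This test takes constant time. If scale $i$ accepts, then $\operatorname{dist}_G(u,v)\le\alpha2^i$ by (P1). If it rejects, then $\pi_k\mathbf 1_X$ equals $2^i$ at $u$ and $0$ at $v$, so $\operatorname{dist}_G(u,v)\ge2^i$ by (P2). By convention, scale $0$ rejects.

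If scale $I$ rejects, we return $\infty$, since all finite distances are less than $2^I$. Otherwise, binary search finds an $i$ such that scale $i$ accepts and scale $i-1$ rejects. We return $\alpha2^i$, which has stretch at most $2\alpha$. The answers depend only on the hierarchy, so Theorem 1.2 applies. ∎

## 5 Dynamic Low-Diameter Decomposition

We first state the distance data structure that we need. We then describe the algorithm and analyze it.

### 5.1 Distances in Hub Graphs

For $C\subseteq V$ and $h\ge0$, the *hub graph* $H_h[C]$ is obtained from $G[C]$ as follows. For every scale $1\le i\le h$, every partition at that scale, and every cluster $X$ of that partition that meets $C$, we add a *hub*. It is joined to each node of $X\cap C$ by an edge of length $\alpha2^i$. By (P1), distances between nodes of $C$ in $H_h[C]$ are at least their distances in $G$.

**Theorem 5.1.** *Let $D\le\alpha2^I$ and $1/\eta\le 24nK$ be positive integers, and set $\lambda=K/\eta$. Let $h$ be the largest positive integer with $4\lambda\alpha2^h\le D$, or $0$ if there is none. Let $S\subseteq C_0\subseteq V$. Suppose that edges are deleted from $G$, that nodes are removed from a set $C$ initially equal to $C_0$, and that scales $1,\dots,h$ evolve by splitting clusters and decreasing margins.*

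*There is a deterministic data structure that can be refreshed whenever these scales satisfy (P1)–(P3). After a refresh, it stores for every $v\in C$ an estimate within $3\eta D$ of*
$$\min\{D,\operatorname{dist}_{H_h[C]}(v,S\cap C)\}.$$
*Its total time is $\tilde O(\operatorname{vol}(C_0)/\eta^3+U)$, where $U$ is the number of changes that nodes of $C$ undergo at these scales.*

We prove this in Section 6. A data structure that has received no update since its last refresh is not refreshed again.

### 5.2 Algorithm Description

At initialization and after each deletion, we process the scales in increasing order. Within a scale, we process the $K$ partitions one after another, using independent randomness. Fix a scale $i$ and one of its partitions, with margin $\pi$. Set
$$\Delta=2^i,\qquad\beta=\frac1{12K\Delta},\qquad\sigma=12K^2\Delta,\qquad D=3K\sigma=\frac{\alpha\Delta}2,\qquad\eta=\frac1{9K}.$$
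With these parameters, Theorem 5.1 has error $3\eta D=\sigma$ and uses only scales up to $h<i$. We write $H[C]$ for $H_h[C]$. Initially, $V$ is the only cluster and $\pi\equiv\Delta$.

**Samples.** Suppose a cluster $C$ is created with node set $C_0$. Let $N=|C_0|$ and $J=\max\{1,\lceil\log_2N\rceil\}$, so that $J<K$. These values stay fixed while $C$ shrinks.

For each *level* $j=1,\dots,J$, we draw $K$ independent *samples*. Each is a list of $n_j=2^{J-j}$ independent uniform nodes of $C_0$. For each sample we run Theorem 5.1 on $C$, with the sample as the set $S$.

**Alarms.** A pair $(j,v)$ with $v\in C$ is an *alarm* if more than $K/2$ of the $K$ estimates for $v$ at level $j$ exceed $3j\sigma$.

**Cuts.** To process the partition, we repeat the following *round*.

1. Refresh the data structures of the partition. If there is no alarm, stop.
2. Let $(j,v)$ be the lexicographically smallest alarm, and let $C$ be the cluster of $v$.
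3. Draw a fresh rounded exponential variable $\delta$ of rate $\beta$, and set $R=(3j-2)\sigma+\delta$.
4. With $d_u=\operatorname{dist}_{H[C]}(v,u)$, set $\pi(u)\leftarrow\min\{\pi(u),|d_u-R|\}$ for $u\in C$.
5. Remove $X=\{u\in C:d_u\le R\}$ from $C$, and create a new cluster $X$.

We call this a *level-$j$ cut* of $C$ with center $v$. It *touches* $u\in C$ if $R>d_u-\Delta$, and it *grazes* $u$ if $|d_u-R|<\Delta$. Only grazed nodes lose margin. Only touched nodes undergo changes, and a touched node that is not grazed moves to $X$.

### 5.3 Analysis

Call a cut *bad* if at least one of the following holds:

- **(a)** $\delta>\sigma$;
- **(b)** $|X|>0.9N$;
- **(c)** it grazes some node for the $K$-th time at this scale, counting all $K$ partitions.

In the following lemmas, we consider the run only up to and including the first bad cut.

**Lemma 5.2.** *Whenever the processing of a scale ends, it satisfies (P1)–(P3).*

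*Proof.* By induction, the smaller scales satisfy (P1)–(P3), so all estimates have error at most $\sigma$.

For (P1), let $u,v\in C$. Neither $(J,u)$ nor $(J,v)$ is an alarm. Since $K$ is odd, some level-$J$ sample gives both nodes an estimate of at most $3J\sigma$. This sample is a single node. As $(3J+1)\sigma<D$, that node is within distance $D$ of both $u$ and $v$ in $H[C]$. Hence $\operatorname{dist}_G(u,v)\le2D=\alpha\Delta$.

Property (P2) holds initially and is preserved by deletions. In a cut, the function $u\mapsto\min\{\Delta,|d_u-R|\}$ is 1-Lipschitz on $G[C]$, so $\pi$ remains 1-Lipschitz there. If an edge $uu'$ is separated, then $d_u\le R<d_{u'}\le d_u+\ell_{uu'}$, so both new margins are at most $\ell_{uu'}$. Edges separated earlier remain valid because margins never increase.

For (P3), each node has been grazed fewer than $K$ times at this scale. It therefore keeps its full margin in some partition. ∎

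**Lemma 5.3.** *Before the first bad cut, each node moves at most $K-1$ times per partition and is touched fewer than $K^2$ times per scale.*

*Proof.* With each move, the value $N$ of the node's cluster drops by a factor of at least $10/9$. This gives the first claim. Every touch moves or grazes the node, so there are at most $K(K-1)+(K-1)$ touches per scale. ∎

Every cut touches its center. Consequently, the number of rounds and the number of clusters are both at most $T=IK(nK+m+1)=n^{O(1)}$.

The next lemma limits what the adversary can learn. It holds for every outcome of the samples.

**Lemma 5.4.** *Each cluster undergoes at most $4n_j$ level-$j$ cuts.*

*Proof.* Every cut removes its center, so there are at most $N\le2n_1$ cuts at level $1$.

Now consider a cut at level $j\ge2$ with center $v$. By the choice of the alarm, $(j-1,v)$ is not an alarm. Hence more than $K/2$ samples of level $j-1$ have a node in $C$ within distance $3(j-1)\sigma+\sigma\le R$ of $v$. These nodes leave $C$ for good. The samples of level $j-1$ have $2Kn_j$ entries in total, so this happens at most $4n_j$ times. ∎

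**Lemma 5.5.** *With high probability, no cut is bad.*

*Proof.* We bound the probability that the first bad cut is of each type.

*Type (a).* Each cut has $\delta>\sigma$ with probability at most $e^{-\beta\sigma}=e^{-K}$. The total probability is at most $Te^{-K}$.

*Type (c).* Fix a node $u$ and a scale. Condition on the entire history before some $\delta$ is drawn, and on the event that the resulting cut touches $u$. By (1), the cut grazes $u$ with probability at most $2\Delta\beta=1/(6K)$.

By Lemma 5.3, a bad cut of type (c) at $u$ requires $K$ grazes among the first $K^2$ touches of $u$. This has probability at most
$$\binom{K^2}{K}(6K)^{-K}\le(e/6)^K\le2^{-K}.$$
Over all nodes and scales, the total is at most $nI2^{-K}$.

*Type (b) but not (a).* Give every cut its own random string, and give every cluster one random string per level. Index cuts and clusters in order of creation. Fix an index $q\le T$ and a level $j$, and let $C$ be the $q$-th cluster.

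Condition on the adversary's coins and on all random strings except the one for level $j$ of $C$. This determines the run up to the creation of $C$, and hence $C_0$. The level-$j$ samples of $C$ remain independent and uniform.

The *transcript* of the run lists the round number and center of every level-$j$ cut of $C$. By Lemma 5.4, there are at most $(Tn+1)^{4n_j}$ possible transcripts.

Given the transcript, we can replay the run without knowing the level-$j$ samples of $C$. In a listed round, we perform the listed cut. In every other round, we follow the algorithm but ignore the level-$j$ alarms of $C$. This is faithful, because in such a round the true run either has no alarm or selects a different one. Moreover, the adversary and all other data structures depend on these samples only through the cuts.

Thus each possible transcript determines, without reference to these samples, at most one set $Y\subseteq C_0$: the set removed by its last listed cut.

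Suppose the first bad cut is a level-$j$ cut of $C$ that satisfies (b) but not (a). Then $R\le(3j-1)\sigma$. Since $(j,v)$ is an alarm, more than $K/2$ samples of level $j$ have no node of $C$ within distance $(3j-1)\sigma$ of $v$. So the true transcript determines a set $Y=X$ with $|Y|>0.9N$ that is disjoint from more than $K/2$ of these samples.

For a fixed set $Y$ of this size, that event has probability at most
$$2^K\cdot10^{-n_jK/2}\le(2/3)^{Kn_j}.$$
A union bound over transcripts gives
$$\big((Tn+1)^4(2/3)^K\big)^{n_j}.$$
Since $n_j\ge1$, this is smaller than any desired inverse polynomial once the constant in $K$ is large enough. A final union bound over $q$ and $j$ completes the proof. ∎

**Theorem 5.6 (Restatement of Theorem 1.2).** *An LDD hierarchy can be maintained in total time $\tilde O(m)$, by splitting clusters and with $O(\log^2n)$ changes per node and scale, with high probability against an adaptive adversary that sees all changes.*

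*Proof.* By Lemma 5.5, we may assume that no cut is bad. Lemmas 5.2 and 5.3 give correctness and the bound on the number of changes. It remains to bound the time.

In each partition, a node belongs to the initial set $C_0$ of at most $K$ clusters. Each cluster runs at most $K^2$ data structures. For each of them $U=\tilde O(|C_0|)$ by Lemma 5.3, so it takes time $\tilde O(\operatorname{vol}(C_0))$. The sum over all clusters and all $IK$ partitions is $\tilde O(m)$.

A deletion or change concerns only polylogarithmically many data structures, namely those of the clusters containing the nodes involved. We maintain the alarms with counters and a priority queue, at logarithmic cost per changed estimate.

To perform a cut, we run Dijkstra's algorithm in $H[C]$ on distances below $R+\Delta$. All edges of a hub have the same length. We scan them only if the hub's distance plus this length is below $R+\Delta$, and then all its neighbors are touched. Each node has at most $IK$ hub edges, so the cost is nearly linear in the volume of the touched nodes. By Lemma 5.3, these costs also sum to $\tilde O(m)$. ∎

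## 6 Dynamic Single-Source Distances

We now prove Theorem 5.1 and then derive Theorem 1.3.

Let $H=H_h[C]$. We form $H^+$ by adding a root $z$, joined to each $v\in C$ by an edge of length $D$ if $v\in S$ and of length $2D$ otherwise. We also reduce every length above $2D$ to $2D$. In this section, $\ell_e$ and $\deg$ refer to the current graph $H^+$.

Let $d(x)=\operatorname{dist}_{H^+}(z,x)$. Then
$$d(v)=D+\min\{D,\operatorname{dist}_H(v,S\cap C)\}\qquad\text{for }v\in C.$$
Hub edges have length at most $D$, so $d\le3D$ everywhere.

Let $B=\tilde O(\operatorname{vol}(C_0))$ be the initial number of edges of $H^+$. The number of edges never grows. Set
$$\rho=\frac{2\lambda}D,\qquad\gamma=\frac1{3072\,\alpha K^4\lambda}.$$
The choice of $h$ gives
$$4\rho\alpha2^h>1,\qquad\text{and}\qquad2\rho\alpha2^h\le1\ \text{ if }h\ge1. \tag{2}$$
Since $\lambda$, $D$, and $B$ are polynomially bounded, the choice of $K$ ensures
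$$e^{\lambda\eta}=e^K>416\,\lambda DB. \tag{3}$$

### 6.1 Descent Directions

We first turn each scale into a family $\mathcal F_i$ of functions $V\to[0,1]$ that sum to $1$. Let $\mathcal F_0$ consist of the indicators of single nodes, and let $\mathcal F_{h+1}$ consist of the constant function $1$. For $1\le i\le h$, the family $\mathcal F_i$ contains, for every $k$ and every cluster $X\in\mathcal P_k$ at scale $i$, the function
$$p=2^{-i}\min\Big\{\pi_k\mathbf 1_X,\ \max\Big\{0,\,2^i-\sum_{k'<k}\pi_{k'}\Big\}\Big\}.$$
These functions sum to $2^{-i}\min\{2^i,\sum_k\pi_k\}$, which equals $1$ by (P3). By (P2), every member of $\mathcal F_i$ is $(K/2^i)$-Lipschitz on $G$. At most $K$ members are nonzero at any node.

Every hub $y$ keeps one of its current neighbors as its *representative* $\bar y$. There are two kinds of *directions*, both equal to $0$ at the root.

1. For $0\le i\le h$, $p\in\mathcal F_i$, and $p'\in\mathcal F_{i+1}$, take $g=\frac{2^i}{2K}\,pp'$ on $C$. Extend it to hubs by $g(y)=g(\bar y)$.
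2. For each hub $y$, take $g=\ell_y\mathbf 1_{\{y\}}$, where $\ell_y$ is the length of its edges.

We discard directions that are identically zero.

**Lemma 6.1.** *Every direction takes values in $[0,D]$ and is 1-Lipschitz on $H^+$. Every node lies in the support of at most $K^3$ directions.*

*Proof.* The range is clear, and it implies the Lipschitz condition on root edges and shortened edges. Directions of the second kind are 1-Lipschitz by definition.

A product $pp'$ is $(2K/2^i)$-Lipschitz on $G$, so $\frac{2^i}{2K}pp'$ is 1-Lipschitz on $G$. On a hub edge $yv$, property (P1) then gives
$$|g(y)-g(v)|\le\operatorname{dist}_G(\bar y,v)\le\ell_y.$$
Finally, a node lies in at most $(h+1)K^2+1\le K^3$ supports. ∎

**Lemma 6.2.** *Let $w$ be a positive function such that $\ln w$ is $\rho$-Lipschitz on $H$. Then $w=\sum_ga_g\,g$ on the nodes of $H$, with coefficients satisfying $|a_g|\le48K\alpha\rho\,w(x)$ for every $x\in\operatorname{supp}g$.*

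*Proof.* For $i\le h$ and each $p\in\mathcal F_i$ that does not vanish on $C$, let $w_p$ be the value of $w$ at some node of $C\cap\operatorname{supp}p$. For the constant function $p\in\mathcal F_{h+1}$, set $w_p=0$. Each family sums to $1$, so on $C$ the following sum telescopes:
$$w=\sum_{i=0}^h\ \sum_{p\in\mathcal F_i,\ p'\in\mathcal F_{i+1}}(w_p-w_{p'})\,pp'. \tag{4}$$

Let $p\in\mathcal F_i$ with $1\le i\le h$. Any two nodes of $C\cap\operatorname{supp}p$ are joined through a hub by a path of length $2\alpha2^i$. By (2), and since $|e^t-1|\le2|t|$ for $|t|\le1$, every such node $v$ satisfies
$$|w_p-w(v)|\le4\rho\alpha2^iw(v)\qquad\text{and}\qquad w_p\le e\,w(v).$$
Both bounds are trivial for $i=0$.

It follows that $|w_p-w_{p'}|\le12\rho\alpha2^iw(v)$ for all $v\in C\cap\operatorname{supp}(pp')$. For $i<h$, apply the first bound to $p$ and to $p'$. For $i=h$, use the second bound and $4\rho\alpha2^h>1$. So in (4), the coefficient of $g=\frac{2^i}{2K}pp'$ has absolute value at most $24K\alpha\rho\,w(v)$.

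If a hub $y$ lies in $\operatorname{supp}g$, then so does $\bar y$, and $w(\bar y)\le e^{1/2}w(y)\le2w(y)$ by (2). This gives the claimed bound at $y$.

At a hub $y$, the sum (4) evaluates to $w(\bar y)$. We correct this with the direction $\ell_y\mathbf 1_{\{y\}}$. Its coefficient has absolute value $|w(y)-w(\bar y)|/\ell_y\le2\rho\,w(y)$. ∎

### 6.2 Algorithm Description and Running Time

We maintain a potential $\varphi$ on $H^+$ with $\varphi(z)=0$, starting from $\varphi\equiv0$. The estimate for $v$ is $\varphi(v)-D$. For an edge $e=xy$, define
$$\theta_{xy}=\frac{\varphi(x)-\varphi(y)}{\ell_e},\qquad c_e=\frac{\cosh(\lambda\theta_{xy})}{4\exp(\lambda)},\qquad f_{xy}=\frac{\sinh(\lambda\theta_{xy})}{4\exp(\lambda)}.$$
We call $\theta_{xy}$ the *slope* of the edge. Note that $|f_{xy}|\le c_e$. The *energy* is
$$\Phi=\sum_{e=xy}\Big(\frac{\ell_ec_e}\lambda+12D-\varphi(x)-\varphi(y)\Big).$$
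It rewards large potentials and penalizes slopes of absolute value above $1$. For a node $x$ and a direction $g$, put
$$r_x=\sum_{e=xy}(1-f_{xy}),\qquad A_x=\sum_{e\ni x}(D+\ell_ec_e),\qquad A(g)=\sum_{x\in\operatorname{supp}g}A_x.$$
Then $r_x=-\partial\Phi/\partial\varphi(x)$. We write $\langle r,g\rangle=\sum_{x\ne z}r_xg(x)$.

**Updates.** Deleted edges are removed from $H^+$. A node that leaves $C$ is removed with all its edges, and so is any hub left without neighbors. When a cluster at a scale up to $h$ is split, the hub edges of the moving nodes are reattached to a new hub. The new hub inherits the potential of the old one. No update alters any other potential.

**Refresh.** A *step* chooses a direction $g$ with
$$|\langle r,g\rangle|\ge\gamma A(g) \tag{5}$$
and adds $\pm\frac\gamma{2\lambda}g$ to $\varphi$, using the sign of $\langle r,g\rangle$. A refresh performs steps and ends in a state where
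$$|\langle r,g\rangle|\le2\gamma A(g)\qquad\text{for every direction }g. \tag{6}$$
The gap between (5) and (6) allows for rounding, as described in Lemma 6.5.

**Lemma 6.3.** *A step along $g$ decreases $\Phi$ by at least $\gamma^2A(g)/(4\lambda)$.*

*Proof.* Let $\tau=\gamma/(2\lambda)$. Since $g$ is 1-Lipschitz, every slope changes by at most $\tau$ during the step. So every $c_e$ grows by a factor of at most $\exp(\lambda\tau)\le2$. Only edges incident to $\operatorname{supp}g$ are affected.

The second derivative of $\Phi$ along $g$ is therefore at most $2\lambda\sum_e\ell_ec_e\le2\lambda A(g)$, where the sum is over these edges. By (5) and Taylor's theorem, the decrease is at least
$$\tau\gamma A(g)-\lambda\tau^2A(g)=\frac{\gamma^2A(g)}{4\lambda}.\qquad∎$$

**Lemma 6.4.** *The energy never increases and always lies in $[0,13DB]$. At all times, $\varphi$ is $(1+\eta)$-Lipschitz on $H^+$ and $\sum_e\ell_ec_e\le25\lambda DB$.*

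*Proof.* Initially $\Phi\le13DB$. Suppose this bound holds, and let $\theta$ be the largest absolute slope. Then $|\varphi|\le3D\theta$. Looking at the steepest edge, we get
$$\tfrac18\exp(\lambda(\theta-1))\le\sum_e\ell_ec_e\le\lambda DB(13+6\theta).$$
The ratio $\exp(\lambda(\theta-1))/(13+6\theta)$ increases with $\theta$. So $\theta>1+\eta$ would imply $\exp(\lambda\eta)\le200\lambda DB$, contradicting (3).

Hence $\theta\le1+\eta\le2$, which also gives the bound on $\sum_e\ell_ec_e$. Moreover $|\varphi|\le6D$, so every term of $\Phi$ is nonnegative.

Removing edges therefore cannot increase $\Phi$. Splitting a hub leaves all terms unchanged, and steps decrease $\Phi$. The lemma follows by induction. ∎

**Lemma 6.5.** *The algorithm can be implemented in total time $\tilde O(B/\eta^3+U)$.*

*Proof.* We store $r_x$ and $A_x$ for every node, together with the list of directions whose support contains it. For every direction, we store its support and values, $\langle r,g\rangle$, and $A(g)$. Directions are named by the clusters that define them and are kept in a search tree.

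By Lemma 6.1, changing or removing the contribution of one edge takes polylogarithmic time. So does recomputing the values of all directions at one node, using the stored $r_x$ and $A_x$.

A change at $v\in C$ moves at most one hub edge. It affects the directions only at $v$, at its hubs, and at the hub it leaves. Removing $v$ from $C$ costs $\tilde O(\deg v)$, including the choice of new representatives. Initialization and all updates thus take time $\tilde O(B+U)$.

A step along $g$ takes time $\tilde O(b)$, where $b=\sum_{x\in\operatorname{supp}g}\deg x\le A(g)/D$. By Lemmas 6.3 and 6.4, the values $b$ over all steps sum to at most
$$52\lambda B/\gamma^2=\tilde O(B/\eta^3).$$

Finally, numbers with $O(\log n)$ bits suffice. All potentials are multiples of $\gamma/(\lambda K2^{h+3})$ and are stored exactly. We round each $c_e$ and $f_{xy}$ to within $\gamma/10$. The resulting errors in $\langle r,g\rangle$ and $A(g)$ are at most $\gamma A(g)/10$ and $\gamma A(g)/5$, respectively.

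We keep a list of the directions whose rounded values satisfy $|\langle r,g\rangle|\ge1.5\gamma A(g)$. Listed directions satisfy (5), and unlisted ones satisfy (6). A refresh takes steps along listed directions until the list is empty. ∎

### 6.3 Accuracy

**Lemma 6.6.** *After a refresh, $|\varphi(v)-d(v)|\le3\eta D$ for every $v\in C$.*

*Proof.* By Lemma 6.4, $\varphi(v)\le(1+\eta)d(v)\le d(v)+2\eta D$. For the lower bound, consider
$$w(x)=\exp\Big(\frac\lambda D\big((1-\eta)d(x)-\varphi(x)\big)\Big),\qquad Z=\sum_{x\ne z}A_xw(x).$$
We have $w(z)=1$, and $\ln w$ is $\rho$-Lipschitz. We estimate $\langle r,w\rangle$ in two ways.

First, expand $w$ by Lemma 6.2. Then (6) and Lemma 6.1 give
$$\langle r,w\rangle\le2\gamma\sum_g|a_g|A(g)\le2\gamma\cdot48K\alpha\rho\cdot K^3Z=\frac Z{16D}. \tag{7}$$

Second, write $W_e=w(x)+w(y)$ for $e=xy$. Regrouping by edges gives
$$\langle r,w\rangle+r_z=\sum_{e=xy}\Big(W_e+f_{xy}\big(w(y)-w(x)\big)\Big).$$
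We claim that the term of each edge $e$ is at least $(D+\ell_ec_e)W_e/(8D)$. Name the endpoints so that $\theta_{xy}\ge0$.

- If $\theta_{xy}\le1$, then $c_e\le1/4$, and the term is at least $\frac34W_e$. This suffices because $\ell_ec_e\le D/2$.
- If $\theta_{xy}>1$, then $f_{xy}=c_e\tanh(\lambda\theta_{xy})\ge c_e/2$. Since $d$ is 1-Lipschitz, $\ln w(y)-\ln w(x)\ge\lambda\eta\ell_e/D\ge\ell_e/D$. Using $\ell_e\le2D$, we obtain
$$w(y)-w(x)\ge W_e\tanh\frac{\ell_e}{2D}\ge\frac{\ell_eW_e}{4D}.$$
So the term is at least $W_e+\ell_ec_eW_e/(8D)$.

Summing over all edges yields
$$\langle r,w\rangle+r_z\ge\frac Z{8D}. \tag{8}$$

Root edges have length at least $D$, so Lemma 6.4 gives $r_z\le B+25\lambda B\le26\lambda B$. Together with (7) and (8), this shows $Z\le416\lambda DB$.

Since $A_v\ge D$, inequality (3) now gives $w(v)\le\exp(\lambda\eta)$. In other words,
$$\varphi(v)\ge(1-\eta)d(v)-\eta D\ge d(v)-3\eta D.\qquad∎$$

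Lemmas 6.5 and 6.6 prove Theorem 5.1.

### 6.4 Putting Everything Together

**Theorem 6.7 (Restatement of Theorem 1.3).** *For $0<\epsilon\le1$, $(1+\epsilon)$-approximate distances from a source $s$ can be maintained under deletions with constant query time and total update time $\tilde O(m/\epsilon^3)$, with high probability against an adaptive adversary.*

*Proof.* If $\epsilon<1/n$, recomputing all distances after every deletion meets the bound. Otherwise, let $\eta=1/\lceil24/\epsilon\rceil$ and maintain the hierarchy of Theorem 1.2.

For each $D=2^0,\dots,2^{I+1}$, run Theorem 5.1 with $C=V$ and $S=\{s\}$, refreshing after each update of the hierarchy. For $C=V$, distances in the hub graph equal those in $G$. The estimates $y_D(v)$ are therefore within $3\eta D$ of $\min\{D,\operatorname{dist}_G(s,v)\}$. We maintain
$$y(v)=\max_D\big(y_D(v)-3\eta D\big)\le\operatorname{dist}_G(s,v).$$

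If $v\ne s$ is reachable, the value $D$ with $D/2<\operatorname{dist}_G(s,v)\le D$ shows that $y(v)\ge(1-12\eta)\operatorname{dist}_G(s,v)$. In this case $y(v)<nW$. If $v$ is unreachable, the largest $D$ gives $y(v)\ge(1-6\eta)\,2nW\ge nW$.

We answer $0$ for $s$, $\infty$ if $y(v)\ge nW$, and $y(v)/(1-12\eta)$ otherwise. The stretch is at most $1/(1-\epsilon/2)\le1+\epsilon$. The answers are determined by the deletions and the changes to the hierarchy, so Theorem 1.2 applies. ∎

## References

[ABKZ22] A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022.

[Agm82] S. Agmon. *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations.* Princeton University Press, 1982.

[ASZ20] A. Andoni, C. Stein, P. Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC 2020.

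[Bar96] Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.

[BCK+24] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, S. Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow from duality. FOCS 2024.

[BFKL21] R. Becker, S. Forster, A. Karrenbauer, C. Lenzen. Near-optimal approximate shortest paths and transshipment in distributed and streaming models. SIAM J. Comput., 2021.

[BGS21] A. Bernstein, M. Probst Gutenberg, T. Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. FOCS 2021.

[BJWY20] O. Ben-Eliezer, R. Jayaram, D. Woodruff, E. Yogev. A framework for adversarially robust streaming algorithms. PODS 2020.

[Che18] S. Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.

[Chu21] J. Chuzhoy. Decremental all-pairs shortest paths in deterministic near-linear time. STOC 2021.

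[CLMW26] B. Cui, H. Li, X. Miao, H. Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.

[CZ20] S. Chechik, T. Zhang. Dynamic low-stretch spanning trees in subpolynomial time. SODA 2020.

[DFH+15] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Generalization in adaptive data analysis and holdout reuse. NIPS 2015.

[ES81] S. Even, Y. Shiloach. An on-line edge-deletion problem. J. ACM, 1981.

[FG19] S. Forster, G. Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. STOC 2019. arXiv:1804.04928.

[FGH21] S. Forster, G. Goranci, M. Henzinger. Dynamic maintenance of low-stretch probabilistic tree embeddings with applications. SODA 2021.

[FNP23] S. Forster, Y. Nazari, M. Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. STOC 2023. arXiv:2211.04217.

[HKN18] M. Henzinger, S. Krinninger, D. Nanongkai. Decremental single-source shortest paths on undirected graphs in near-linear total update time. J. ACM, 2018.

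[HLS24] B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024.

[KMP24] R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.

[Li20] J. Li. Faster parallel algorithm for approximate shortest path. STOC 2020.

[ŁN22] J. Łącki, Y. Nazari. Near-optimal decremental hopsets with applications. ICALP 2022.

[MPX13] G. L. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.

[RGH+22] V. Rozhoň, C. Grunau, B. Haeupler, G. Zuzic, J. Li. Undirected $(1+\epsilon)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. STOC 2022.

[She17] J. Sherman. Generalized preconditioning and undirected minimum-cost flow. SODA 2017.

[TZ05] M. Thorup, U. Zwick. Approximate distance oracles. J. ACM, 2005.
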